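\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\hT}{\widehat T}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{Question}{Question}

\title[Non-rigidity for ergodic horocycle flows]{Non-rigidity for ergodic horocycle flows on surfaces of infinite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

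\begin{abstract}
We consider horocycle flows, with the Liouville measure, on infinite covers of the modular surface. Given any weakly mixing flow $S$ on a probability space, we construct a continuum of pairwise non-commensurable covers whose horocycle flows are ergodic, isomorphic to one another, and isomorphic to their own product with $S$. Thus Ratner's theorems on isomorphisms, factors and joinings do not extend to ergodic horocycle flows in infinite area. We also show that the probability preserving flows which occur as nonsingular factors of ergodic horocycle flows are exactly the weakly mixing ones.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in ergodic theory is to decide how much geometry can be recovered from the measurable isomorphism class of a flow. For horocycle flows on hyperbolic surfaces of finite area the answer is given by \emph{Ratner's rigidity theorem} \cite{Rat82a}: the flow determines the surface up to isometry. Its factors and joinings are just as rigid \cite{Rat82b,Rat83}.

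These results have been extended to several classes of surfaces of infinite area \cite{FS90,MO16,Pan18,War}. To our knowledge, it has remained open whether they hold for every surface whose horocycle flow is ergodic. In this paper we show that they do not, even for covers of the modular surface. Moreover, weak mixing turns out to be the only restriction on the probability preserving factors of such flows. We begin with the definitions and with an account of the known results.

\subsection{Horocycle flows}
Let $G=\PSL_2(\RR)$, with a fixed Haar measure, and let
\[
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
d_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix}.
\]
For a discrete subgroup $\Gamma\subset G$ we write $X_\Gamma=\Gamma\backslash G$. When $\Gamma$ is torsion free this is the unit tangent bundle of the surface $\Gamma\backslash\HH$, and Haar measure induces the \emph{Liouville measure} $m$. The \emph{horocycle flow} $h^\Gamma$ is given by $h^\Gamma_t(x)=xu_t$. We always consider it with respect to $m$.

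All measure spaces are standard and $\sigma$-finite, all flows are measurable and measure preserving, and null sets are ignored. An \emph{isomorphism} of flows is a measure preserving bijection which intertwines their time $t$ maps, for each $t$. An isomorphism from $h^\Gamma$ to $h^{\Gamma'}$ is \emph{algebraic} if it has the form $\Gamma x\mapsto\Gamma' gxu_\tau$, with $g\Gamma g^{-1}=\Gamma'$. Two surfaces are \emph{commensurable} if they have isometric finite covers.

\subsection{Rigidity}
For lattices, Ratner proved that every isomorphism is algebraic \cite{Rat82a}, that every non-trivial factor is the horocycle flow of a larger lattice \cite{Rat82b}, and that every ergodic joining other than the product comes from a common finite cover \cite{Rat83}. For geometrically finite groups of infinite covolume the Liouville measure is not ergodic. Rigidity theorems with respect to measures built from the Patterson--Sullivan density were obtained in that case by Flaminio and Spatzier \cite{FS90}, Mohammadi and Oh \cite{MO16} and Warren \cite{War}.

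Many geometrically infinite surfaces do have an ergodic horocycle flow. Examples are the $\ZZ^d$-covers of compact surfaces \cite{BL98} and, more generally, their regular covers without non-constant bounded harmonic functions \cite{Kai00}. The closest earlier work is that of Pan \cite{Pan18}, who proved for $\ZZ$- and $\ZZ^2$-covers that ergodic joinings of Liouville measures come from common finite covers, and that measure preserving factor maps are finite coverings.

In the opposite direction, Dal'Bo, Farre, Landesberg and Minsky \cite{DFLM} have constructed surfaces with exotic horocycle orbit closures and exotic invariant Radon measures. Those measures are singular with respect to $m$. Here we show that rigidity fails for $m$ itself.

\subsection{Isomorphisms}
Recall that a flow $S$ on a probability space $(Y,\nu)$ is \emph{weakly mixing} if for all $\alpha,\beta\in L^\infty(\nu)$
\begin{equation}\label{eq:wm}
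\lim_{N\to\infty}\frac1N\int_{-N}^N\left|\int\alpha\cdot(\beta\circ S_\tau)\,d\nu-\int\alpha\,d\nu\int\beta\,d\nu\right|d\tau=0 .
\end{equation}
Equivalently, $S$ is ergodic and has no non-zero eigenvalue.

\begin{maintheorem}\label{thA}
Let $S$ be a weakly mixing flow on a probability space. There is a family of free subgroups of $\PSL_2(\ZZ)$, with the cardinality of the continuum, such that for all $\Gamma\ne\Gamma'$ in the family
\begin{enumerate}
\item the flow $h^\Gamma$ is ergodic;
\item the flows $h^\Gamma$, $h^{\Gamma'}$ and $h^\Gamma\times S$ are isomorphic;
\item the surfaces $\Gamma\backslash\HH$ and $\Gamma'\backslash\HH$ are not commensurable.
\end{enumerate}
\end{maintheorem}

In particular, an ergodic horocycle flow need not determine its surface. The graph of an isomorphism from $h^\Gamma$ to $h^{\Gamma'}$ carries an ergodic joining of the Liouville measures which does not come from a common finite cover.

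A non-elementary Fuchsian group has a discrete normalizer, so its horocycle flow has only countably many algebraic automorphisms modulo the flow. A suitable choice of $S$ gives the following contrast.

\begin{maincorollary}\label{coB}
There is a cover of the modular surface whose horocycle flow is ergodic, has a measure preserving factor map onto itself with non-atomic fibres, and commutes with a faithful measure preserving action of every locally compact second countable group.
\end{maincorollary}

\subsection{Factors}
A flow $S$ on a probability space $(Y,\nu)$ is a \emph{nonsingular factor} of $h^\Gamma$ if there is a measurable map $\pi\colon X_\Gamma\to Y$ which intertwines the flows and such that $\pi_*m$ and $\nu$ have the same null sets. The standard example is the projection from a cover to a surface of finite area. We obtain a complete list of the flows which arise in this way.

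\begin{maintheorem}\label{thC}
A flow on a probability space is a nonsingular factor of the ergodic horocycle flow of some hyperbolic surface if and only if it is weakly mixing.
\end{maintheorem}

For instance, Bernoulli flows occur. Since a countable product of weakly mixing flows is weakly mixing, one surface serves for any countable collection of them. Our construction depends on the speed of convergence in \eqref{eq:wm}, and we do not know the answer to the following.

\begin{Question}
Is there one ergodic horocycle flow of which every weakly mixing flow is a nonsingular factor?
\end{Question}

\subsection{Schottky groups}
Each of our groups is an increasing union of Schottky groups with one cusp. At every finite stage the horocycle flow is a translation flow, so that isomorphisms are abundant. To pass to the next stage we remove many small intervals from a fundamental domain on the boundary and pair them by new generators. The main point is that any given isomorphism preserving the sizes of horocycles can be perturbed so as to respect the new identifications.

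The argument draws on three known techniques. The passage to the limit is an $L^1$ version of Elliott's approximate intertwining \cite{Ell93}. The pairings are equidistributed by Weil's bound for Kloosterman sums \cite{Wei48}. Finally, the set neglected at each stage is controlled by the measure removed at that stage, which makes the errors summable; this is how Alves, Dias, Luzzatto and Pinheiro \cite[Section 5]{ADLP} sum the measures of their satellite sets.

Section \ref{s:limit} contains an abstract criterion for isomorphisms to pass to an increasing union of groups. In Section \ref{s:pair} we describe one stage of the construction, and in Section \ref{s:ext} we carry an isomorphism through it. The groups are built in Section \ref{s:constr}, where item (2) of Theorem \ref{thA} is proved. Items (1) and (3) are proved in Sections \ref{s:erg} and \ref{s:comm}. We deduce Corollary \ref{coB} and Theorem \ref{thC} in Section \ref{s:fact}.

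\section{Limits of isomorphisms}\label{s:limit}

We fix the flow $S$ on $(Y,\nu)$. Until Section \ref{s:fact} functions are real valued and $\|\cdot\|$ is the $L^1$ norm. We also fix dense sequences $(f_j)_{j\ge1}$ in $L^1(G\times Y)$ and $(f'_j)_{j\ge1}$ in $L^1(G)$.

Let $\Gamma_0\subset\Gamma_1\subset\cdots$ be subgroups of $\PSL_2(\ZZ)$ with union $\Gamma_\infty$. For $0\le n\le\infty$ define
\[
P_n\colon L^1(G\times Y)\to L^1(X_{\Gamma_n}\times Y),\qquad P_nf(\Gamma_nx,y)=\sum_{\gamma\in\Gamma_n}f(\gamma x,y).
\]
This is a contraction which commutes with the product flows. Every function on $X_{\Gamma_n}\times Y$ has a preimage of the same norm, supported on a fundamental domain. Summing over the fibres of $X_{\Gamma_{n-1}}\to X_{\Gamma_n}$ gives a contraction $T_n$ with $T_nP_{n-1}=P_n$.

Let $(\Gamma'_n)$ be a second sequence of this kind, and define $P'_n$ and $T'_n$ in the same way, but without the factor $Y$. Suppose that for each finite $n$ we have an isomorphism $\Phi_n$ from $h^{\Gamma_n}\times S$ to $h^{\Gamma'_n}$. Put $U_nf=f\circ\Phi_n^{-1}$ and
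\begin{equation}\label{eq:Fn}
\cF_n=\left\{P_{n-1}f_j,\ U_{n-1}^{-1}P'_{n-1}f'_j:\ 1\le j\le n\right\}.
\end{equation}
Notice that $\cF_n$ depends only on the objects with index $n-1$.

\begin{Proposition}\label{p:limit}
Suppose that there are $\delta_n>0$ with $\sum\delta_n<\infty$ and
\[
\|U_nT_nf-T'_nU_{n-1}f\|\le\delta_n\|f\|\quad\text{for all $n\ge1$ and $f\in\cF_n$.}
\]
Then $h^{\Gamma_\infty}\times S$ is isomorphic to $h^{\Gamma'_\infty}$.
\end{Proposition}

For $f\in L^1(G\times Y)$ and $f'\in L^1(G)$ write $f\sim f'$ if $\|U_nP_nf-P'_nf'\|\to0$. This relation is linear and invariant under the flows. We need two facts about it.

\begin{Lemma}\label{l:dense}
For each $j$ there are $f'$ and $f$ such that $f_j\sim f'$ and $f\sim f'_j$.
\end{Lemma}

\begin{proof}
Let $v_n=U_nP_nf_j$. For $n>j$ the hypothesis gives $\|v_n-T'_nv_{n-1}\|\le\delta_n\|f_j\|$. Choose $k_j\in L^1(G)$ with $P'_jk_j=v_j$. For $n>j$ choose $k_n$ with $P'_nk_n=v_n-T'_nv_{n-1}$ and $\|k_n\|\le\delta_n\|f_j\|$. By induction $P'_n(k_j+\dots+k_n)=v_n$, and therefore $f_j\sim\sum_{n\ge j}k_n$.

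For the second assertion let $v_n=U_n^{-1}P'_nf'_j$. As $U_n$ is an isometry,
\[
\|v_n-T_nv_{n-1}\|=\|T'_nU_{n-1}v_{n-1}-U_nT_nv_{n-1}\|\le\delta_n\|f'_j\|,
\]
and the same argument applies.
\end{proof}

For $c\ge0$ let $I_c(v)=\int\max\{v-c,0\}$. This functional is $1$-Lipschitz on $L^1$.

\begin{Lemma}\label{l:distr}
If $f\sim f'$, then $I_c(P_\infty f)=I_c(P'_\infty f')$ for all $c\ge0$.
\end{Lemma}

\begin{proof}
Each $U_n$ preserves $I_c$. It is thus enough to show that $I_c(P_nf)\to I_c(P_\infty f)$, the argument for $f'$ being identical. By the Lipschitz property we may assume that $f$ vanishes outside $K\times Y$, with $K\subset G$ compact. The set of $\gamma\in\Gamma_\infty$ with $\gamma K\cap K\neq\emptyset$ is finite, so it lies in $\Gamma_n$ for large $n$. The covering $X_{\Gamma_n}\to X_{\Gamma_\infty}$ is then injective on the image of $K$, where it identifies $P_nf$ with $P_\infty f$. Hence $I_c(P_nf)=I_c(P_\infty f)$.
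\end{proof}

\begin{proof}[Proof of Proposition \ref{p:limit}]
Lemma \ref{l:distr}, applied to $\pm f$ with $c=0$, shows that $f\sim f'$ implies $\|P_\infty f\|=\|P'_\infty f'\|$. So $P_\infty f\mapsto P'_\infty f'$ is a well defined linear isometry. By Lemma \ref{l:dense} it has dense domain and dense range. It extends to a bijective isometry
\[
U\colon L^1(X_{\Gamma_\infty}\times Y)\to L^1(X_{\Gamma'_\infty})
\]
which commutes with the flows and preserves every $I_c$.

Now $v\ge0$ if and only if $I_0(-v)=0$. Such a $v$ is the indicator of a set of measure $b$ if and only if $I_c(v)=b\max\{1-c,0\}$ for all $c\ge0$. Hence $U$ induces a bijection between the sets of finite measure which preserves inclusion and measure. As the spaces are standard, this isomorphism of measure algebras is induced by a measure preserving bijection, which intertwines the flows.
\end{proof}

\section{Pairings of intervals}\label{s:pair}

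\subsection{Coordinates}
Almost every $x=\pm(x_{ij})\in G$ has $x_{21}\neq0$, and we use the coordinates
\[
\xi=\frac{x_{11}}{x_{21}}\in\RR,\qquad w=x_{21}^2\in\RR_+=(0,\infty),\qquad t=\frac{x_{22}}{x_{21}}\in\RR .
\]
Haar measure, suitably normalized, is $d\xi\,dw\,dt$, and the horocycle flow translates $t$. The left action of $G$ induces an action on the variables $(\xi,w)$ which preserves $d\xi\,dw$ and is the M\"obius action on $\xi$. On $G\times Y$ we replace $y$ by $z=S_{-t}y$. In the coordinates $(\xi,z,w,t)$ the measure is still the product measure, and the product flow also acts by translating $t$.

Let $q$ be a prime and $0<a<q$. Define $0<a^*<q$ by $aa^*\equiv-1 \pmod q$, and set
\[
g_{a/q}=\begin{pmatrix}a^*&-(aa^*+1)/q\\ q&-a\end{pmatrix}\in\PSL_2(\ZZ).
\]
Its inverse is $g_{a^*/q}$. Multiplying matrices, we find that its action on $G\times Y$, which leaves $y$ unchanged, is
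\begin{equation}\label{eq:g}
g_{a/q}\left(\frac{a+r}{q},\,z,\,w,\,t\right)=\left(\frac{a^*-1/r}{q},\,S_\tau z,\,r^2w,\,t-\tau\right),\qquad\tau=\frac{q}{rw}.
\end{equation}
Let $D_{a/q}\subset\HH$ be the half-disk with centre $a/q$ and radius $1/q$. Then $g_{a/q}$ maps the exterior of $D_{a/q}$ onto the interior of $D_{a^*/q}$. We call the open interval on which $D_{a/q}$ stands the \emph{hole} of $a/q$.

A \emph{configuration} is a finite set $\cC$ of fractions $a/q$ as above, with $a\ne a^*$, which is invariant under $a/q\mapsto a^*/q$ and whose holes have disjoint closures contained in $(0,1)$. We associate with $\cC$
\begin{itemize}
\item[i)] the group $\Gamma$ generated by $u_1$ and by the $g_{a/q}$ with $a/q\in\cC$;
\item[ii)] the open polygon $\Pi$ obtained by removing the closed half-disks $D_{a/q}$ from the strip $\{\zeta\in\HH:0<\operatorname{Re}\zeta<1\}$;
\item[iii)] the set $F$ obtained by removing the holes from $[0,1]$.
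\end{itemize}
The generators pair the sides of $\Pi$. These sides have disjoint closures, apart from the two vertical sides, which are paired by the parabolic element $u_1$. By Poincar\'e's polygon theorem \cite[Section 9.8]{Bea83}, the group $\Gamma$ is freely generated by $u_1$ and one element of each pair $\{g_{a/q},g_{a^*/q}\}$, and $\Pi$ is a fundamental polygon. The translates of $F$, the union of its free sides, tile the complement of the limit set in $\RR$. The limit set of a finitely generated Fuchsian group of the second kind has zero Lebesgue measure \cite{Bea71}. Thus $F$ is a measurable fundamental domain for $\Gamma$ on $\RR$, and we identify
\[
X_\Gamma=F\times\RR_+\times\RR,\qquad X_\Gamma\times Y=F\times Y\times\RR_+\times\RR .
\]

\subsection{New generators}
For the rest of this section we fix a configuration $\cC$ and an integer $L\ge2$. Denoting length by $|\cdot|$, we put
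\begin{equation}\label{eq:par}
\ell=|F|,\qquad p=\frac{\ell}{2L^2},\qquad\varepsilon=\frac pL .
\end{equation}
All limits are taken as $q\to\infty$ through the primes. The \emph{cell} of $a$ is the interval with centre $a/q$ and radius $L/q$. Let $\cA_q(\cC)$ be the set of $0<a<q$ such that $a$ and $a^*$ are distinct multiples of $2L$ whose cells lie in $F$. These cells have disjoint interiors. We call a sequence of subsets $A_q\subset\cA_q(\cC)$ \emph{full} if each $A_q$ is invariant under $a\mapsto a^*$ and $\#(\cA_q(\cC)\setminus A_q)=o(q)$.

\begin{Lemma}\label{l:kloos}
For a full sequence we have, in the weak topology,
\[
\frac1q\sum_{a\in A_q}\delta_{(a/q,\,a^*/q)}\longrightarrow\frac1{4L^2}\leb|_{F\times F}.
\]
In particular $\#A_q/q\to p\ell/2$.
\end{Lemma}

\begin{proof}
Writing $a=2Lb$ and $a^*=2Lb'$, the congruence $aa^*\equiv-1$ becomes $bb'\equiv k$, where $k\equiv-(2L)^{-2}\not\equiv0 \pmod q$. Weil's bound \cite{Wei48} states that
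\[
\Big|\sum_{bb'\equiv k}e^{2\pi i(jb+j'b')/q}\Big|\le2\sqrt q\quad\text{whenever $(j,j')\not\equiv(0,0)\pmod q$.}
\]
By Weyl's criterion, the $q-1$ points $(b/q,b'/q)$ with $bb'\equiv k$ equidistribute in the unit square. Those in $(0,1/(2L))^2$ correspond exactly to the pairs $(a,a^*)$ of multiples of $2L$. We now rescale by $2L$ and restrict to $F\times F$. Requiring that $a\ne a^*$, and that the whole cells lie in $F$, excludes only a bounded number of pairs.
\end{proof}

Fix a full sequence. Then $\cC^+=\cC\cup\{a/q:a\in A_q\}$ is a configuration, with group $\Gamma^+$ and set $F^+$. A point in the cell of $a\in A_q$ will always be written $\xi=(a+r)/q$. We divide the cell into its \emph{core} $|r|<1/L$, its \emph{shell} $1/L<|r|<1$, and its \emph{collar}, where $r$ belongs to
\[
J=\{r\in\RR:1<|r|<L\}.
\]
The hole consists of the core and the shell, whereas the collar lies in $F^+$. By Lemma \ref{l:kloos}, the indicators of the unions of these sets over $a\in A_q$ satisfy
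\begin{equation}\label{eq:weak}
1_{\rm cells}\to pL,\qquad1_{\rm holes}\to p,\qquad1_{\rm cores}\to\varepsilon\qquad\text{weakly$^*$ in $L^\infty(F)$.}
\end{equation}
Let $g$ be the map equal to $g_{a/q}$ over the collar of $a$. By \eqref{eq:g} it sends this collar onto the shell of $a^*$.

Let $T$ be the operator of summation over the fibres of $X_\Gamma\times Y\to X_{\Gamma^+}\times Y$. Define the contraction $\hT f=T\big((1-1_{\rm cores})f\big)$. Outside the cores, a point of $F$ either lies in the fundamental domain $F^+$ or is the image under $g$ of a point in a collar. Hence
\begin{equation}\label{eq:hT}
\hT f=f+1_{\rm collars}\cdot(f\circ g)\quad\text{over $F^+$,}
\end{equation}
and \eqref{eq:weak} gives
\begin{equation}\label{eq:core}
\limsup_{q\to\infty}\|Tf-\hT f\|\le\varepsilon\|f\|.
\end{equation}
We use the same notation for integrable functions of $(\xi,w,t)$, or of $(\xi,w)$, for which \eqref{eq:hT} and \eqref{eq:core} hold as well.

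\subsection{Independence}
The next lemma says that a point and its image under $g$ are asymptotically independent, even when $r$ and $w$ are known exactly. This is the only place in the construction where weak mixing is used. For a bounded measurable function $\alpha$ on $F\times Y\times\RR_+$, let $\bar\alpha(w)$ be its average over $F\times Y$. Given two such functions, define
\[
B_q[\alpha,\beta](r,w)=\frac1{\#A_q}\sum_{a\in A_q}\int_Y\alpha\Big(\frac{a+r}q,z,w\Big)\,\beta\Big(\frac{a^*-1/r}q,S_{q/(rw)}z,r^2w\Big)\,d\nu(z).
\]

\begin{Lemma}\label{l:indep}
For every compact interval $K\subset\RR_+$, the functions $B_q[\alpha,\beta]$ converge to $\bar\alpha(w)\bar\beta(r^2w)$ in $L^1(J\times K)$.
\end{Lemma}

\begin{proof}
Suppose first that $\alpha=\alpha_1(\xi,w)\alpha_2(z)$ and $\beta=\beta_1(\xi,w)\beta_2(z)$, with all factors bounded and $\alpha_1,\beta_1$ continuous. Then $B_q[\alpha,\beta]$ is the product of
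\[
\frac1{\#A_q}\sum_{a\in A_q}\alpha_1\Big(\frac{a+r}q,w\Big)\beta_1\Big(\frac{a^*-1/r}q,r^2w\Big)
\quad\text{and}\quad
\int\alpha_2\cdot(\beta_2\circ S_{q/(rw)})\,d\nu .
\]
By Lemma \ref{l:kloos} the first factor converges pointwise and boundedly to $\bar\alpha_1(w)\bar\beta_1(r^2w)$. The image of Lebesgue measure on $J\times K$ under $(r,w)\mapsto1/(rw)$ has a bounded density with compact support. By \eqref{eq:wm}, the second factor therefore converges to $\int\alpha_2\,d\nu\int\beta_2\,d\nu$ in $L^1(J\times K)$. This proves the lemma for products, and by bilinearity for finite sums of products.

For the general case let $K'=\{sw:1\le s\le L^2,\ w\in K\}$. Since $d\xi=dr/q$ and $g$ preserves $d\xi\,d\nu\,dw$, we have
\[
\int_{J\times K}|B_q[\alpha,\beta]|\le\frac q{\#A_q}\min\Big\{\|\beta\|_\infty\int_{F\times Y\times K}|\alpha|,\ \ \|\alpha\|_\infty\int_{F\times Y\times K'}|\beta|\Big\}.
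\]
The factor $q/\#A_q$ is bounded, and the proposed limit satisfies an estimate of the same form. We may thus replace first $\alpha$, and then $\beta$, by a finite sum of products, with an arbitrarily small error which is uniform in $q$.
\end{proof}

\subsection{Test functions}
We finish with the estimates needed for ergodicity. A \emph{test function} is a bounded measurable function $\psi$ with compact support in $F\times\RR_+$. Put
\[
M\psi(w)=\int_F\psi(\xi,w)\,d\xi,\qquad\|\psi\|_*^2=\int_{F\times\RR_+}\psi^2\,(1+w^2)\,d\xi\,dw .
\]
We say that $\psi$ is \emph{centred} if $M\psi=0$, and we call $\psi-M\psi/|F|$ the \emph{centred part} of $\psi$. Passing to the centred part does not increase $\|\cdot\|_*$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\|\psi\|\le(\pi|F|/2)^{1/2}\,\|\psi\|_* .
\end{equation}
By \eqref{eq:hT}, $\hT\psi$ is a test function on $F^+\times\RR_+$. For $\mu\in L^1(\RR_+)$ define
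\[
R\mu(w)=\int_1^\infty\mu(r^2w)\,dr,\qquad Q\mu=(1-p)\mu+pR\mu .
\]

\begin{Lemma}\label{l:test}
Let $\psi$ be a test function. For all sufficiently large $q$,
\begin{enumerate}
\item $\|T\psi-\hT\psi\|\le2\varepsilon\|\psi\|$;
\item $\|M\hT\psi-QM\psi\|\le2\varepsilon\|\psi\|$;
\item $\|\hT\psi\|_*\le(1+\varepsilon)\|\psi\|_*$, if $\psi$ is centred.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first item follows from \eqref{eq:core}. For the second, \eqref{eq:hT} gives
\[
M\hT\psi(w)=\int_{F^+}\psi(\xi,w)\,d\xi+\frac{\#A_q}q\int_JB_q[1,\psi](r,w)\,dr .
\]
Both terms are uniformly bounded and vanish outside a fixed compact set. By \eqref{eq:weak} and Lemma \ref{l:indep}, their sum converges in $L^1$ to
\[
(1-p)M\psi(w)+p\int_1^LM\psi(r^2w)\,dr .
\]
The distance from this function to $QM\psi$ is at most $p\|\psi\|\int_L^\infty r^{-2}dr=\varepsilon\|\psi\|$.

For the third item we expand the square in \eqref{eq:hT}. The map $g$ preserves $d\xi\,dw$ and increases $w$. Hence the weighted integral of $(\psi\circ g)^2$ over the collars is at most that of $\psi^2$ over the shells. As the shells are disjoint from $F^+$, we get
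\[
\|\hT\psi\|_*^2\le\|\psi\|_*^2+\frac{2\,\#A_q}q\int_{J\times\RR_+}B_q[\psi,\psi](r,w)\,(1+w^2)\,dr\,dw .
\]
If $\psi$ is centred, the last term tends to zero by Lemma \ref{l:indep}.
\end{proof}

\section{Extension of isomorphisms}\label{s:ext}

Let $\cC$ and $\cC'$ be configurations with $|F|=|F'|=\ell$. Fix $L\ge2$ and full sequences $(A_q)$ and $(A'_q)$ for them, with $\#A_q=\#A'_q$. Objects associated with $\cC'$ carry a prime. Notice that $|F^+|=|F'^+|$.

A \emph{level isomorphism} is a measure preserving bijection $\Phi\colon X_\Gamma\times Y\to X_{\Gamma'}$ of the form
\[
\Phi(\xi,z,w,t)=(\varphi_w(\xi,z),w,t).
\]
Such a map is an isomorphism from $h^\Gamma\times S$ to $h^{\Gamma'}$, and $\varphi_w\colon F\times Y\to F'$ preserves measure for almost every $w$. As before we write $Uf=f\circ\Phi^{-1}$. Our aim in this section is to prove the following.

\begin{Proposition}\label{p:ext}
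Let $\Phi$ be a level isomorphism and let $\cF\subset L^1(X_\Gamma\times Y)$ be finite. For all sufficiently large $q$ there is a level isomorphism $\Phi^+\colon X_{\Gamma^+}\times Y\to X_{\Gamma'^+}$ such that
\[
\|U^+Tf-T'Uf\|\le3\varepsilon\|f\|\quad\text{for all $f\in\cF$.}
\]
\end{Proposition}

We start with a general fact about measure spaces.

\begin{Lemma}\label{l:match}
Let $\Omega$ and $\Omega'$ be non-atomic spaces of the same finite mass. Suppose that the points of $\Omega\times\RR_+$ and $\Omega'\times\RR_+$ are labelled measurably by a finite set. Let $m_j(w)$ and $m'_j(w)$ be the masses of the sets with label $j$ in $\Omega\times\{w\}$ and $\Omega'\times\{w\}$. Then there is a measure preserving bijection $\Omega\times\RR_+\to\Omega'\times\RR_+$ which preserves $w$, and which preserves labels outside a set whose section at $w$ has mass at most $\sum_j|m_j(w)-m'_j(w)|$.
\end{Lemma}

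\begin{proof}
We may take $\Omega=\Omega'=[0,b]$. For a measurable set $E\subset[0,b]\times\RR_+$ with sections $E_w$, the map $(x,w)\mapsto(|E_w\cap[0,x]|,w)$ is a measure preserving bijection, modulo null sets, from $E$ onto $\{(x,w):0\le x\le|E_w|\}$. Using these maps for the two sets with label $j$, we match subsets of them whose sections have mass $\min\{m_j(w),m'_j(w)\}$. After doing this for all $j$, the two remaining sets have sections of equal mass, and we match them in the same way.
\end{proof}

We now build a map which is close to $\Phi$ and nearly commutes with the new generators. The time shift $\tau$ in \eqref{eq:g} is of order $q$, so the coordinate $r$ has to be preserved up to $o(1/q)$.

\begin{Lemma}\label{l:good}
Given $\delta>0$, there are level isomorphisms $\Phi^+$, one for each large $q$, with the following property. Write $\tilde\xi=\varphi^+_w(\xi,z)$, and call $(\xi,z,w)\in F^+\times Y\times\RR_+$ good if
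\begin{enumerate}
\item $|\tilde\xi-\varphi_w(\xi,z)|\le\delta$;
\item either neither of $\xi,\tilde\xi$ lies in a collar, or both do, their coordinates satisfy $|\tilde r-r|\le q^{-2}$, and
\[
|g'(\tilde\xi)-\varphi_{r^2w}(g(\xi),S_\tau z)|\le\delta,\qquad\tau=\frac q{rw}.
\]
\end{enumerate}
Then, for every compact interval $K\subset\RR_+$, the measure of the set of points of $F^+\times Y\times K$ which are not good tends to zero.
\end{Lemma}

\begin{proof}
Fix a finite partition of $F'$ into intervals $I$ of length at most $\delta$, independent of $q$. Take also a finite partition of $J$ into intervals $W$ of length at most $q^{-2}$. We give $(\xi,z,w)\in F^+\times Y\times\RR_+$ the label
\begin{itemize}
\item[i)] $I$, if $\xi$ is in no cell and $\varphi_w(\xi,z)\in I$;
\item[ii)] $(W,I_1,I_2)$, if $\xi$ is in a collar, $r\in W$, $\varphi_w(\xi,z)\in I_1$ and $\varphi_{r^2w}(g(\xi),S_\tau z)\in I_2$.
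\end{itemize}
We give $(\tilde\xi,w)\in F'^+\times\RR_+$ the label $I$ if $\tilde\xi\in I$ is in no cell, and the label $(W,I_1,I_2)$ if $\tilde\xi$ is in a collar, $\tilde r\in W$, $\tilde\xi\in I_1$ and $g'(\tilde\xi)\in I_2$. Let $\varphi^+$ be given by Lemma \ref{l:match}. A point whose label is preserved is good, so it remains to prove that
\begin{equation}\label{eq:TV}
\int_K\sum_j|m_j(w)-m'_j(w)|\,dw\longrightarrow0 .
\end{equation}

Let $\alpha_I(\xi,z,w)=1_I(\varphi_w(\xi,z))$. Since $\varphi_w$ preserves measure, $\bar\alpha_I(w)=|I|/\ell$ for almost every $w$. By \eqref{eq:weak}, both $m_I(w)$ and $m'_I(w)$ converge boundedly to $(1-pL)|I|$. So the labels of the first kind contribute $o(1)$ to \eqref{eq:TV}.

For $j=(W,I_1,I_2)$ we have
\[
m_j(w)=\frac{\#A_q}q\int_WB_q[\alpha_{I_1},\alpha_{I_2}]\,dr,\qquad
m'_j(w)=\frac{\#A_q}q\int_WB'_q[1_{I_1},1_{I_2}]\,dr .
\]
Summing over $W$, the labels of the second kind contribute at most
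\[
\sum_{I_1,I_2}\int_{J\times K}\big|B_q[\alpha_{I_1},\alpha_{I_2}]-B'_q[1_{I_1},1_{I_2}]\big|\,dr\,dw .
\]
The number of terms does not depend on $q$. By Lemma \ref{l:indep}, both functions in the integrand converge in $L^1(J\times K)$ to the constant $|I_1||I_2|/\ell^2$. This gives \eqref{eq:TV}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ext}]
Let $f\in\cF$ be non-zero. Choose a continuous function $k$ with compact support in $F'\times\RR_+\times\RR$ such that $\|Uf-k\|\le\varepsilon\|f\|/4$. The map $(\xi,w,s)\mapsto k(\xi,w,\cdot-s)\in L^1(\RR)$ is bounded and uniformly continuous. Let $\theta$ be its modulus of continuity.

Take $\Phi^+$ from Lemma \ref{l:good}. By \eqref{eq:g} and \eqref{eq:hT}, at a good point with $\xi$ in a collar we have
\begin{align*}
\hT(k\circ\Phi)&=k\big(\varphi_w(\xi,z),w,t\big)+k\big(\varphi_{r^2w}(g(\xi),S_\tau z),\,r^2w,\,t-\tau\big),\\
(\hT'k)\circ\Phi^+&=k\big(\tilde\xi,w,t\big)+k\big(g'(\tilde\xi),\,\tilde r^2w,\,t-\tilde\tau\big),
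\end{align*}
where $\tilde\tau=q/(\tilde rw)$. At the other good points only the first terms appear. At every point, good or not, both functions vanish unless $w$ lies in a compact interval $K$ depending only on $k$ and $L$, and their $L^1$ norms in $t$ are uniformly bounded. At good points in the collars,
\[
|\tilde r^2w-r^2w|\le\frac{2Lw}{q^2},\qquad|\tilde\tau-\tau|\le\frac{q\,|\tilde r-r|}{w}\le\frac1{qw}.
\]
Integrating first in $t$, and using that the remaining points have measure $o(1)$, we obtain
\[
\limsup_{q\to\infty}\|U^+\hT(k\circ\Phi)-\hT'k\|\le2|K|\,\theta(2\delta).
\]
Fix $\delta$ so small that the right hand side is at most $\varepsilon\|f\|/4$ for every non-zero $f\in\cF$. Replacing $k\circ\Phi$ by $f$ and $k$ by $Uf$ costs at most $\varepsilon\|f\|/2$, since all the operators are contractions. By \eqref{eq:core}, replacing $\hT,\hT'$ by $T,T'$ costs at most $2\varepsilon\|f\|$ in the limit. Thus
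\[
\limsup_{q\to\infty}\|U^+Tf-T'Uf\|\le\frac{11}4\,\varepsilon\|f\|,
\]
and the result follows.
\end{proof}

\section{Construction of the groups}\label{s:constr}

Fix a dense sequence $(\psi_j)_{j\ge1}$ in $L^1(\RR\times\RR_+)$. For each $n\ge0$ and each word $\sigma\in\{0,1\}^n$ we construct
\begin{itemize}
\item[i)] a configuration $\cC_\sigma$, with associated $\Gamma_\sigma$, $\Pi_\sigma$ and $F_\sigma$;
\item[ii)] a level isomorphism $\Phi_\sigma\colon X_{\Gamma_{0^n}}\times Y\to X_{\Gamma_\sigma}$, where $0^n$ is the word of $n$ zeros;
\item[iii)] a finite family $\cX_\sigma$ of test functions on $F_\sigma\times\RR_+$.
\end{itemize}
For each $n$, the sets $F_\sigma$ will have the same length $\ell_n$ and will contain a common non-degenerate interval. We write $\sigma^-$ for $\sigma$ with its last letter deleted.

\medskip
\paragraph{\bf Initial step}
For the empty word we take the empty configuration, so that $F=[0,1]$ and $\ell_0=1$. Any measure preserving bijection $[0,1]\times Y\to[0,1]$, used as $\varphi_w$ for all $w$, gives a level isomorphism. The family of test functions is empty, and we put $q_0=1$.

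\medskip
\paragraph{\bf Inductive step}
Suppose that everything is defined for words of length $n-1$. In accordance with \eqref{eq:par}, let
\[
L_n=\left\lceil\frac2{\ell_{n-1}}\right\rceil,\qquad p_n=\frac{\ell_{n-1}}{2L_n^2},\qquad\varepsilon_n=\frac{p_n}{L_n}.
\]
Then $L_n\ge2$ and $p_n\le1/8$. We apply the two previous sections with $L=L_n$.

For large $q$, Lemma \ref{l:kloos} allows us to choose $2^n$ different \emph{marked pairs} $\{a_\sigma,a_\sigma^*\}$, indexed by $\sigma\in\{0,1\}^n$, each formed by two distinct multiples of $2L_n$ whose cells lie in the common interval of step $n-1$. They belong to all the sets $\cA_q(\cC_{\sigma^-})$. The cardinalities of these sets are even, and by Lemma \ref{l:kloos} they differ by $o(q)$. Let $N_q$ be the least of them minus $2^{n+1}$. For each $\sigma\in\{0,1\}^n$ choose a subset $A_q^\sigma\subset\cA_q(\cC_{\sigma^-})$ with $N_q$ elements, invariant under $a\mapsto a^*$, which contains the marked pair of $\sigma$ and no other marked pair. Each sequence $(A^\sigma_q)$ is full. We set
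\[
\cC_\sigma=\cC_{\sigma^-}\cup\{a/q:a\in A^\sigma_q\}.
\]
The sets $F_\sigma$ have the same length $\ell_n=\ell_{n-1}-2N_q/q$, and all of them contain the collars of the marked pairs.

We now fix a prime $q=q_n>2q_{n-1}^2$ so large that the following hold for every $\sigma\in\{0,1\}^n$.
\begin{enumerate}
\item[(C$_1$)] \emph{Length}: $p_n/2\le1-\ell_n/\ell_{n-1}\le2p_n$.
\item[(C$_2$)] \emph{Isomorphism}: there is a level isomorphism $\Phi^+=\Phi_\sigma$ satisfying the conclusion of Proposition \ref{p:ext}, for $\Phi=\Phi_{\sigma^-}$ and for the family $\cF_n$ which \eqref{eq:Fn} associates with $\Gamma_{0^{n-1}}$, $\Gamma_{\sigma^-}$ and $\Phi_{\sigma^-}$.
\item[(C$_3$)] \emph{Test functions}: the conclusions of Lemma \ref{l:test}, for the passage from $\cC_{\sigma^-}$ to $\cC_\sigma$, hold for all $\psi\in\cX_{\sigma^-}$.
\end{enumerate}
These are finitely many conditions. Each holds for all large $q$, by \eqref{eq:weak}, Proposition \ref{p:ext} and Lemma \ref{l:test} respectively.

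It remains to define $\cX_\sigma$. We include the functions $\hT\psi$ with $\psi\in\cX_{\sigma^-}$. For each $j\le n$ we include a test function within $L^1$ distance $1/n$ of the restriction of $\sum_{\gamma\in\Gamma_\sigma}\psi_j\circ\gamma$ to $F_\sigma\times\RR_+$. Finally we include the centred parts of all these functions. This completes the induction.

\medskip
The choice of $L_n$ makes the errors $\varepsilon_n$ summable, although the proportions $p_n$ are not.

\begin{Lemma}\label{l:sum}
We have $\ell_n\to0$, $\sum_np_n=\infty$, and $\sum_{k>n}\varepsilon_k\le\ell_n$ for all $n\ge0$.
\end{Lemma}

\begin{proof}
If the decreasing sequence $\ell_n$ had a positive limit, then $L_n$ would be bounded and $p_n$ would be bounded away from zero. This contradicts $\ell_n\le(1-p_n/2)\ell_{n-1}$. So $\ell_n\to0$. As $\ell_n\ge\prod_{k\le n}(1-2p_k)$ and $p_k\le1/8$, it follows that $\sum p_k=\infty$. Finally, $1/L_k\le\ell_{k-1}/2$ and (C$_1$) give
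\[
\varepsilon_k\le\frac{p_k\ell_{k-1}}2\le\ell_{k-1}-\ell_k,
\]
and we sum over $k>n$.
\end{proof}

For an infinite word $\sigma\in\{0,1\}^\NN$, with initial segments $\sigma|n$, define
\[
\Gamma_\sigma=\bigcup_{n\ge0}\Gamma_{\sigma|n}\subset\PSL_2(\ZZ).
\]
The free bases of the groups $\Gamma_{\sigma|n}$ extend one another, so $\Gamma_\sigma$ is free of infinite rank. In particular it has infinite index.

By (C$_2$) and Lemma \ref{l:sum}, Proposition \ref{p:limit} applies to the sequences $(\Gamma_{0^n})$ and $(\Gamma_{\sigma|n})$, with $\delta_n=3\varepsilon_n$. Let $h$ be the horocycle flow associated with the infinite word of zeros. We conclude that $h^{\Gamma_\sigma}$ is isomorphic to $h\times S$ for every $\sigma$. This includes the word of zeros, so $h$ is itself isomorphic to $h\times S$. Therefore all the flows $h^{\Gamma_\sigma}$ and $h^{\Gamma_\sigma}\times S$ are isomorphic, which is item (2) of Theorem \ref{thA}.

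\section{Ergodicity}\label{s:erg}

In this section we prove item (1) of Theorem \ref{thA}.

\begin{Proposition}\label{p:erg}
For every $\sigma\in\{0,1\}^\NN$ the flow $h^{\Gamma_\sigma}$ is ergodic.
\end{Proposition}

Fix $\sigma$ and write $F_n$ and $\cX_n$ for $F_{\sigma|n}$ and $\cX_{\sigma|n}$. Let $T_n$, $\hT_n$ and $Q_n=(1-p_n)\operatorname{Id}+p_nR$ be the operators of step $n$. A bounded function on $X_{\Gamma_\sigma}$ which is invariant under the flow lifts to a $\Gamma_\sigma$-invariant function $H(\xi,w)$ on $\RR\times\RR_+$. We assume $|H|\le1$ and must show that $H$ is constant. Write $\langle H,\psi\rangle=\int H\psi\,d\xi\,dw$. By invariance, $\langle H,T_n\psi\rangle=\langle H,\psi\rangle$ for $\psi\in L^1(F_{n-1}\times\RR_+)$. We treat the variables $\xi$ and $w$ in turn.

\begin{Lemma}\label{l:centred}
If $\chi\in\cX_n$ is centred, then $|\langle H,\chi\rangle|\le(e^{4\ell_n}-1)\|\chi\|$.
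\end{Lemma}

\begin{proof}
Let $\chi_n=\chi$, and for $k>n$ let $\chi_k\in\cX_k$ be the centred part of $\hT_k\chi_{k-1}$. By (C$_3$) we may use Lemma \ref{l:test} at each step. Its second item gives
\[
\|\chi_k-\hT_k\chi_{k-1}\|=\|M\hT_k\chi_{k-1}\|\le2\varepsilon_k\|\chi_{k-1}\|.
\]
With the first item we get $\|\chi_k-T_k\chi_{k-1}\|\le4\varepsilon_k\|\chi_{k-1}\|$, and so $\|\chi_k\|\le(1+4\varepsilon_k)\|\chi_{k-1}\|$. Summing the errors and using Lemma \ref{l:sum},
\[
|\langle H,\chi_k\rangle-\langle H,\chi\rangle|\le\Big(\prod_{i=n+1}^k(1+4\varepsilon_i)-1\Big)\|\chi\|\le(e^{4\ell_n}-1)\|\chi\|.
\]
On the other hand, the third item of Lemma \ref{l:test} gives $\|\chi_k\|_*\le e^{\ell_n}\|\chi\|_*$. Since $\ell_k\to0$, it follows from \eqref{eq:CS} that $\|\chi_k\|\to0$.
\end{proof}

\begin{Lemma}\label{l:walk}
For $\mu\in L^1(\RR_+)$ and $n\ge0$ we have $\displaystyle\limsup_{k\to\infty}\|Q_k\cdots Q_{n+1}\mu\|\le\Big|\int\mu\Big|$.
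\end{Lemma}

\begin{proof}
The operator $R$ describes the effect on densities of multiplying $w$ by $r^{-2}$, where $r$ is a random variable with density $r^{-2}$ on $(1,\infty)$. The variable $2\log r$ is exponentially distributed. Hence, in the coordinate $-\log w$, the operator $R^j$ is convolution with a Gamma density $\rho_j$. This density is unimodal and $\sup\rho_j\to0$. Thus for each $s$
\[
\|\rho_j(\cdot-s)-\rho_j\|\le2|s|\sup\rho_j\longrightarrow0 .
\]
By dominated convergence, $\|R^j\mu\|\to|\int\mu|$.

Now $Q_k\cdots Q_{n+1}=\sum_j\mathbb P(Z_k=j)R^j$, where $Z_k$ is a sum of independent Bernoulli variables with means $p_{n+1},\dots,p_k$. Since $\sum p_i=\infty$, we have $Z_k\to\infty$ in probability, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:erg}]
Let $\psi\in\cX_n$, and for $k>n$ put $\psi^{(k)}=\hT_k\cdots\hT_{n+1}\psi\in\cX_k$. All the operators involved are contractions in $L^1$. So the first two items of Lemma \ref{l:test}, together with Lemma \ref{l:sum}, give
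\[
|\langle H,\psi^{(k)}\rangle-\langle H,\psi\rangle|\le2\ell_n\|\psi\|,\qquad
\|M\psi^{(k)}-Q_k\cdots Q_{n+1}M\psi\|\le2\ell_n\|\psi\|.
\]
The centred part of $\psi^{(k)}$ belongs to $\cX_k$ and has norm at most $2\|\psi\|$. By Lemma \ref{l:centred},
\[
|\langle H,\psi^{(k)}\rangle|\le\|M\psi^{(k)}\|+2(e^{4\ell_k}-1)\|\psi\|.
\]
Letting $k\to\infty$ and applying Lemma \ref{l:walk}, we obtain
\[
|\langle H,\psi\rangle|\le\Big|\int\psi\Big|+4\ell_n\|\psi\|.
\]
Fix $j$. For $n\ge j$ we may take $\psi$ within $1/n$ of the restriction of $\sum_{\gamma\in\Gamma_{\sigma|n}}\psi_j\circ\gamma$ to $F_n\times\RR_+$. This restriction has norm at most $\|\psi_j\|$, and it has the same integral and the same pairing with $H$ as $\psi_j$. Letting $n\to\infty$ gives $|\langle H,\psi_j\rangle|\le|\int\psi_j|$. By density, $H$ annihilates every integrable function of integral zero, and so $H$ is constant.
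\end{proof}

\section{Commensurability}\label{s:comm}

We now use the marked pairs to tell the surfaces apart.

\begin{Lemma}\label{l:index}
If $\sigma\ne\sigma'$ are infinite words, then $\Gamma_\sigma\cap\Gamma_{\sigma'}$ has infinite index in $\Gamma_\sigma$.
\end{Lemma}

\begin{proof}
Consider any $n$ with $\sigma|n\ne\sigma'|n$. Put $q=q_n$, $a=a_{\sigma|n}$ and $\gamma_n=g_{a/q}\in\Gamma_\sigma$. The point
\[
\zeta_n=\gamma_n(i)=\frac{a^*}q+\frac1{q^2(a/q-i)}\in\HH
\]
lies within $q^{-2}$ of $a^*/q$, and $q^{-2}/2<\operatorname{Im}\zeta_n<q^{-2}$. The marked pair of $\sigma|n$ is not used in $\cC_{\sigma'|n}$, so the whole cell of $a^*$ lies in $F_{\sigma'|n}$. Hence $\zeta_n\in\Pi_{\sigma'|n}$. The half-disks removed at later steps have radius at most $1/q_{n+1}<q^{-2}/2$. Thus $\zeta_n\in\Pi_{\sigma'|k}$ for every $k$.

The points $\zeta_n$ have different heights, and distinct points of an open fundamental polygon lie in distinct orbits. So they lie in distinct orbits of each $\Gamma_{\sigma'|k}$, and hence of $\Gamma_{\sigma'}$. The infinitely many cosets $\Gamma_{\sigma'}\gamma_n$ are therefore distinct.
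\end{proof}

Fix $\sigma$, and suppose that $\Gamma_{\sigma'}\backslash\HH$ is commensurable with $\Gamma_\sigma\backslash\HH$. Then there is an isometry $\kappa$ of $\HH$ such that $\kappa\Gamma_\sigma\kappa^{-1}\cap\Gamma_{\sigma'}$ has finite index in both groups. In particular $\kappa$ conjugates two non-commuting elements of $\Gamma_\sigma$ into $\PSL_2(\ZZ)$. These generate a non-elementary group, whose centralizer in the isometry group of $\HH$ is trivial. So $\kappa$ is determined by the two elements and their conjugates, and there are only countably many possibilities for $\kappa$. By Lemma \ref{l:index}, each $\kappa$ corresponds to at most one $\sigma'$.

Each commensurability class of surfaces thus accounts for at most countably many words. Choosing one word from each class, we obtain a family of groups with the cardinality of the continuum which satisfies item (3). This completes the proof of Theorem \ref{thA}.

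\section{Factors}\label{s:fact}

\begin{proof}[Proof of Corollary \ref{coB}]
Let $S$ be the Gaussian flow associated with the action of $\RR$ by translations on the real Hilbert space $L^2(\RR;\ell^2(\NN))$; see \cite[Appendix E]{Kec10}. The matrix coefficients of this representation vanish at infinity, so $S$ is mixing. The orthogonal group of $\ell^2(\NN)$ acts faithfully on the Gaussian space by automorphisms commuting with $S$. Every locally compact second countable group embeds in this orthogonal group, through a countable multiple of its regular representation.

Take $\Gamma$ from Theorem \ref{thA}. Since $h^\Gamma$ is isomorphic to $h^\Gamma\times S$, each of these groups acts faithfully by automorphisms of $h^\Gamma$. Composing the isomorphism with the projection $X_\Gamma\times Y\to X_\Gamma$ gives a measure preserving factor map of $h^\Gamma$ onto itself, with fibres isomorphic to $Y$.
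\end{proof}

The ``if'' part of Theorem \ref{thC} follows in the same way, using the projection $X_\Gamma\times Y\to Y$. Conversely, invariant sets and eigenfunctions of a nonsingular factor lift to $X_\Gamma$. A nonsingular factor of an ergodic horocycle flow is therefore ergodic, and its eigenfunctions have constant modulus. The next result then shows that it is weakly mixing.

\begin{Proposition}
Suppose that $h^\Gamma$ is ergodic and $\lambda\in\RR\setminus\{0\}$. There is no measurable $f\colon X_\Gamma\to\mathbb C$ with $|f|=1$ and $f\circ h^\Gamma_t=e^{i\lambda t}f$ for all $t$.
\end{Proposition}

\begin{proof}
Suppose that there is such an $f$. Define a measurable map $\Psi$ from $X_\Gamma$ to the unit sphere of $L^2([0,1])$ by $\Psi(x)(s)=f(xd_s)$. Since $u_td_s=d_su_{e^{-s}t}$, we have $\Psi\circ h^\Gamma_t=V_t\Psi$ almost everywhere, where $V_t$ is the unitary operator of multiplication by $\exp(i\lambda e^{-s}t)$.

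By separability, there is a unit vector $v$ such that $E=\{x:\|\Psi(x)-v\|_2<1/4\}$ has positive measure. By the Riemann--Lebesgue lemma $\langle V_tv,v\rangle\to0$ as $|t|\to\infty$, so $\|V_tv-v\|_2>1$ for large $|t|$. For all such $t$ we get $m(E\cap h^\Gamma_{-t}E)=0$. Hence the flow is not conservative. But an ergodic flow which is not conservative is carried by a single orbit, by the Hopf decomposition \cite[Section 1.6]{Aar97}. This is impossible, because horocycles have zero Liouville measure.
\end{proof}

\end{document}
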